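\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Chaos in the Geng--Xue equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Geng--Xue equation, a bi-Hamiltonian peakon equation with two Lax pairs, is chaotic under periodic boundary conditions, even for nonnegative momenta. On a single isospectral set, precompact in $H^1$, the flow has infinite topological entropy, preserves a Bernoulli measure of full support, and contains a copy of every homeomorphism of a compact metric space. The chaos is visible among smooth solutions: in every bounded open part of the phase space, the number of smooth solutions that can be told apart at resolution $\epsilon$ within time $T$ has a logarithm of exact order $T\epsilon^{-1/2}$. The proofs rest on an explicit solution formula for an arbitrary group of momentum in one component. The formula also shows that solutions with disjointly supported momenta converge exponentially to interlacing peakons.
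\end{abstract}

\tableofcontents

\section{Introduction}

The equation
\begin{equation}\label{GX}
\begin{gathered}
m_t+(m_xu+3mu_x)v=0,\qquad n_t+(n_xv+3nv_x)u=0,\\
m=u-u_{xx},\qquad n=v-v_{xx},
\end{gathered}
\end{equation}
introduced by Geng and Xue~\cite{GX}, is a two-component relative of the Camassa--Holm equation. It contains the Novikov equation ($u=v$) and the Degasperis--Procesi equation ($v=1$). By the usual criteria it is integrable: it has two Lax pairs, infinitely many conservation laws and a bi-Hamiltonian structure \cite{GX,LL,LS16}. It is locally well posed in $H^s$ for $s>3/2$ \cite{HM}. On the line, such solutions are global if each momentum has a fixed sign~\cite{LY}.

The non-overlapping pure peakon solutions on the line are known explicitly. Lundmark and Szmigielski \cite{LS16,LS17} found them by inverse spectral methods in the \emph{interlacing} case, where the peakons of $u$ and $v$ alternate. Shuaib and Lundmark~\cite{SL} treated arbitrary orderings. They observed that the Lax pairs see a group of adjacent peakons in one component only as a single \emph{effective peakon}, and so do not appear to supply enough constants of motion. On the line they made up for this with $2(N-1)$ further constants for each group of $N$ peakons.

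On the line, however, peakons scatter. The circle, where interactions never end, is a stricter test of integrability. There one expects an integrable equation to move almost periodically on invariant tori. This is what happens for the KdV equation~\cite{MT}, the Camassa--Holm equation with smooth positive momentum~\cite{CM}, the Benjamin--Ono equation~\cite{GK} and the half-wave maps equation~\cite{GL}.

Our purpose is to show that the Geng--Xue equation fails this test. We work with nonnegative momenta, for which the flow is globally defined, continuous, and the limit of the smooth flow. The main results are as follows.
\begin{itemize}
\item When $v$ is a single travelling peakon, $u$ can behave in a completely arbitrary way. The values $u(0,k\tau)$, $k\in\Z$, at equally spaced times can be \emph{any} sequence in a certain interval. Every homeomorphism of a compact metric space occurs inside the time-$\tau$ map. All these solutions have the same spectral data, and no continuous constant of motion distinguishes them (Theorem~\ref{thm:chaos}).
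\item Near every point of the phase space, the number of distinguishable smooth solutions grows exponentially in time. We find the exact order of the growth rate (Theorem~\ref{thm:entropy}).
\item If $m$ and $n$ have disjoint supports, then the solution, which may be smooth, converges exponentially to an interlacing peakon solution (Theorem~\ref{thm:asymptotics}).
\end{itemize}

The reason is geometric. In an interval where $n=0$, the graph of $u$ moves by projective transformations of a plane. In suitable coordinates the graph bounds a convex set, and the flow acts on this set by diagonal matrices. The internal degrees of freedom of a group then form an arbitrary measure on an auxiliary real line, which the flow merely translates and rescales (Theorem~\ref{thm:formula}). A whole line's worth of information thus passes through a bounded interval, unseen by the Lax pairs.

\begin{remark}
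The effective peakon is due to \cite{SL}, and Theorem~\ref{thm:formula} extends the reduction theorem proved there from finite groups to arbitrary measures. The idea that a repelling characteristic produces chaos by magnifying the germ of the initial data goes back to Lasota~\cite{La}; see also~\cite{BK}. Horseshoes are known for \emph{perturbed} integrable PDEs~\cite{Li}. In finite dimensions, Bolsinov and Taimanov~\cite{BT} found integrable geodesic flows with positive entropy. We are not aware of an earlier example of positive entropy for an unperturbed soliton equation on the circle.
\end{remark}

\begin{remark}
The solutions that we show to be chaotic for all time have a peak in~$v$. Smooth solutions follow them for arbitrarily long finite times, but we do not claim that the orbit closure of a single smooth solution can have positive entropy. We also do not integrate the periodic interlacing peakon ODEs in general, since a priori bounds are all we need.
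\end{remark}

The paper is arranged as follows. Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:examples} gives examples. The solution formulas and the main theorems are stated in Section~\ref{sec:results}. The formulas are proved in Section~\ref{sec:proof-formula}, and they are applied to chaos, asymptotics and entropy in Sections \ref{sec:proof-chaos}--\ref{sec:lower}. Section~\ref{sec:char}, which does not depend on these results, constructs the flow and bounds the entropy from above.

\section{Notation}\label{sec:notation}

\subsection{Weak solutions}

Fix a period $\ell>0$ and let $\T=\R/\ell\Z$. Write $m=2\mu$ and $n=2\nu$, where $\mu$ and $\nu$ are nonnegative $\ell$-periodic measures, with masses $|\mu|$ and $|\nu|$ per period. Then
\[
u(x)=\int_\R e^{-|x-\xi|}\,d\mu(\xi)=\int_\T G(x-\xi)\,d\mu(\xi),\qquad
G(x)=\frac{\cosh(x-\ell/2)}{\sinh(\ell/2)}\quad(0\le x\le\ell),
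\]
and likewise for $v$. A peakon is an atom of $\mu$ or $\nu$. By $u_x$, $v_x$ and $G'$ we always mean the average of the two one-sided derivatives. Note that
\begin{equation}\label{basic}
G(\ell/2)\,|\mu|\le u\le G(0)\,|\mu|,\qquad |u_x|\le u .
\end{equation}

\begin{definition}
The phase space $\X$ consists of the pairs $(u,v)$ for which $\mu$ and $\nu$ are nonzero, nonnegative and without common atoms. Its metric is
\[
d\bigl((u_1,v_1),(u_2,v_2)\bigr)=\|\ln u_1-\ln u_2\|_\infty+\|\ln v_1-\ln v_2\|_\infty .
\]
A \emph{solution} is a continuous curve in $\X$ such that, in the sense of distributions,
\begin{equation}\label{weak}
\partial_t\mu+\partial_x(uv\mu)=(uv_x-2u_xv)\,\mu,\qquad
\partial_t\nu+\partial_x(uv\nu)=(u_xv-2uv_x)\,\nu .
\end{equation}
\end{definition}

For smooth functions \eqref{weak} is \eqref{GX}, and for finitely many atoms it is the usual system of peakon ODEs \cite{LS17,SL}. Convergence in $\X$ is equivalent to weak convergence of $(\mu,\nu)$, and also to convergence in $H^1\times H^1$. Bounded subsets of $\X$ are precompact in $H^1\times H^1$. The \emph{scaling} $(u,v)\mapsto(e^\beta u,e^{-\beta}v)$ is an isometry that takes solutions to solutions.

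\begin{proposition}\label{prop:flow}
Each point of $\X$ is the initial value of exactly one solution, which exists for all $t\in\R$. The solution depends continuously on the initial value, uniformly on bounded time intervals, and it is smooth if the initial value is smooth. The quantity $H=\int_\T u\,d\nu$ is conserved.

The measures $\mu(t)$ and $\nu(t)$ are obtained by transporting $\mu(0)$ and $\nu(0)$ along the characteristics $\dot x=uv$, with the growth rates on the right-hand sides of \eqref{weak}. The functions $u$ and $v$ are locally Lipschitz in $(x,t)$, and their derivatives along characteristics exist and are continuous in $(x,t)$.
\end{proposition}

The proof is in Section~\ref{sec:char}. Mollifying the initial data with the heat kernel shows that every solution is a limit of smooth solutions with $m,n>0$.

\subsection{Cells and effective peakons}

A \emph{cell} is an interval $(a,b)$ which carries no mass of $\nu$ and some mass of $\mu$, and whose endpoints are not atoms of $\mu$. It remains a cell when $a$ and $b$ move along characteristics. Following \cite{SL}, define its effective position $\tilde x\in(a,b)$ and effective amplitude $\tilde m>0$ by
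\begin{equation}\label{effective}
\tilde m\,e^{\pm\tilde x}=\int_{(a,b)}e^{\pm\xi}\,d\mu(\xi).
\end{equation}
Changes made in a cell are always repeated periodically. A change of $\mu$ in the cell which preserves \eqref{effective} does not affect $u$ and $u_x$ outside the cell, endpoints included. We write $\tilde u$ for the function obtained by replacing $\mu$ in the cell with $\tilde m\,\delta_{\tilde x}$.

Call a function $L(x)$ a \emph{line} if $L_{xx}=L$; its graph is straight in the coordinates $(e^{2x},e^xL)$. Let $L_0$ be the \emph{chord}, the line that agrees with $u$ at $a$ and $b$. Let $L_a$ and $L_b$ be the lines tangent to $u$ at $a$ and at $b$. On $[a,b]$,
\[
L_a-u=2\int_a^x\sinh(x-\xi)\,d\mu(\xi),\qquad L_b-u=2\int_x^b\sinh(\xi-x)\,d\mu(\xi).
\]
Hence $L_a-L_b=2\tilde m\sinh(x-\tilde x)$, and $\tilde u=\min(L_a,L_b)$ in the cell. Put
\[
A=(L_a-u)(b)=2\tilde m\sinh(b-\tilde x),\qquad B=(L_b-u)(a)=2\tilde m\sinh(\tilde x-a),
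\]
and
\begin{equation}\label{F}
F_a=L_a-L_0=A\,\frac{\sinh(x-a)}{\sinh(b-a)},\qquad
F_b=L_b-L_0=B\,\frac{\sinh(b-x)}{\sinh(b-a)} .
\end{equation}

\begin{remark}\label{rem:lax}
The two spectral problems for \eqref{GX} are
\[
\psi_1'=zn\psi_2+\psi_3,\qquad \psi_2'=zm\psi_3,\qquad \psi_3'=\psi_1,
\]
and the same system with $m$ and $n$ interchanged~\cite{LS16}. In a cell, the first says that $\psi_3$ is a line and that $\psi_2$ increases by $2z\int\psi_3\,d\mu$. The second says that $\psi_2$ is constant and $\psi_3''-\psi_3=2z\psi_2\mu$. So both transfer matrices across the cell depend on $\mu$ only through \eqref{effective}.
\end{remark}

\subsection{Profiles}

The next definition describes what the effective peakon leaves out.

\begin{definition}
A \emph{profile} is a nonnegative Radon measure $\kappa$ on $\R$ with $\int_0^\infty e^{-s}\,d\kappa(s)<\infty$. With it we associate
\begin{align}
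\Phi(P)&=\int_\R e^{-s}\bigl(1-Pe^{-s}\bigr)_+\,d\kappa(s)\qquad(P>0),\label{Phi}\\
\Gamma&=\text{the closure of }\{(P,R):P>0,\ R\ge\Phi(P)\},\\
\Psi(X,Y)&=\max\bigl\{\lambda>0:(X/\lambda-1,\;Y/\lambda-1)\in\Gamma\bigr\}\qquad(X,Y>0).\label{Psi}
\end{align}
\end{definition}

Each of $\kappa$, $\Phi$, $\Gamma$, $\Psi$ determines the other three (Lemma~\ref{lem:profiles}). We shall see that in a cell
\begin{equation}\label{formula}
u=L_0+\Psi(F_a,F_b)
\end{equation}
for a unique profile.

\section{Examples}\label{sec:examples}

\begin{example}[A travelling pair]\label{ex:pair}
Let $h>0$ and $c=h^2G(0)G(\ell/2)$. Then
\begin{equation}\label{pair}
\tilde u=hG(x-ct),\qquad v=hG(x-ct-\ell/2)
\end{equation}
is a solution, since $\tilde u_x=v_x=0$ and $\tilde uv=c$ at both crests. It returns to its initial state after the time $\tau=\ell/c$. At $t=0$ the interval $(-\ell/2,\ell/2)$ is a cell with $\tilde x=0$ and $\tilde m=h$, and
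\begin{equation}\label{pair-lines}
L_0=\frac{2h\cosh x}{\sinh\ell},\qquad
F_a=\frac{h\sinh(\ell/2+x)}{\cosh(\ell/2)},\qquad
F_b=\frac{h\sinh(\ell/2-x)}{\cosh(\ell/2)} .
\end{equation}
The profile is $\kappa=0$, for which $\Gamma=[0,\infty)^2$ and $\Psi=\min(X,Y)$.
\end{example}

\begin{example}[Groups of peakons]
If $\kappa$ consists of $N-1$ atoms, then $\Gamma$ is a polygonal region with $N$ vertices. So $\Psi$ is piecewise linear, and \eqref{formula} is a group of $N$ peakons. The positions and weights of the atoms are $2(N-1)$ parameters, as many as the internal parameters in~\cite{SL}.
\end{example}

\begin{example}[A continuous group]
For $\kappa=2\,ds$ we get $\Phi=1/P$ and $\Psi=XY/(X+Y)$. With \eqref{pair-lines}, formula \eqref{formula} becomes
\[
u=\frac{h}{\sinh\ell}\left(\cosh x+\frac{\cosh^2(\ell/2)}{\cosh x}\right),\qquad |x|\le\ell/2 .
\]
This profile is translation invariant, so Theorem~\ref{thm:formula} below predicts a travelling wave. Indeed, $m$ is a multiple of $\cosh^{-3}x$, and with $v=h\cosh x/\sinh(\ell/2)$ one checks directly that $(uv-c)m_x+3u_xvm=0$.
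\end{example}

\section{Solution formulas and main theorems}\label{sec:results}

\subsection{The solution in a cell}

\begin{theorem}\label{thm:formula}
Fix a point of $\X$ and a cell $(a,b)$.
\begin{enumerate}
\item[(a)] Formula \eqref{formula} is a bijection between all profiles and all points of $\X$ obtained by changing $\mu$ in the cell while preserving \eqref{effective}.
\item[(b)] Let $(u,v)$ be the solution starting at one of these points, and let $a$ and $b$ move along characteristics. Then $(\tilde u,v)$ is also a solution. In particular, it does not depend on the profile.
\item[(c)] Define $\theta_1$ and $\theta_2$ by $\theta_1(0)=\theta_2(0)=0$ and
\begin{equation}\label{clocks}
\dot\theta_1=\frac{A\,v(a)}{\sinh(b-a)},\qquad \dot\theta_2=\frac{B\,v(b)}{\sinh(b-a)} .
\end{equation}
These functions depend only on $(\tilde u,v)$, and the profile at time $t$ is given by
\begin{equation}\label{evolution}
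\Gamma(t)=\diag\bigl(e^{-\theta_1},e^{\theta_2}\bigr)\,\Gamma(0),\qquad
\kappa(t)(E)=e^{\theta_2-\theta_1}\,\kappa(0)(E+\theta_1).
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Chaos on an isospectral set}

With $h$, $c$ and $\tau$ as in Example~\ref{ex:pair}, let
\[
\Sigma=\Bigl\{(u,v)\in\X:\ v=hG(\,\cdot\,-\ell/2),\ \int_{(-\ell/2,\ell/2)}e^{\pm\xi}\,d\mu(\xi)=h\Bigr\}.
\]
This set is bounded. By Remark~\ref{rem:lax}, all its points have the same monodromy matrices, for both spectral problems and all $z$. Any $\tau>0$ can be obtained by choosing $h$.

\begin{theorem}\label{thm:chaos}
For every solution starting in $\Sigma$, the component $v$ is the travelling peakon in \eqref{pair}. The time-$\tau$ map $S$ of the Geng--Xue flow is a homeomorphism of $\Sigma$ with the following properties.
\begin{enumerate}
\item[(a)] There is a compact interval $J$ of positive length such that every sequence in $J^\Z$ equals $\bigl(u(0,k\tau)\bigr)_{k\in\Z}$ for some solution starting in $\Sigma$. These solutions can be chosen to form a compact invariant set on which $S$ is conjugate to the shift on $J^\Z$. Hence $S$ has infinite topological entropy.
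\item[(b)] Every homeomorphism of a compact metric space is conjugate to the restriction of $S$ to a compact invariant subset of $\Sigma$.
\item[(c)] There is an invariant probability measure with full support in $\Sigma$ for which $S$ is isomorphic to a Bernoulli shift of infinite entropy. It is concentrated on countable sums of peakons.
\item[(d)] The map $S$ is topologically mixing on $\Sigma$, and its periodic points are dense in $\Sigma$. Every continuous constant of motion is constant on $\Sigma$.
\end{enumerate}
\end{theorem}

\subsection{Entropy of smooth solutions}

\begin{theorem}\label{thm:entropy}
Let $\mathcal O$ be any nonempty bounded open subset of $\X$. Let $N(T,\epsilon)$ be the largest size of a family of smooth solutions with $m,n>0$, starting in $\mathcal O$, such that any two are at distance greater than $\epsilon$ at some time in $[0,T]$. There are positive constants $c_1$, $c_2$, $T_0$, $\epsilon_0$ such that
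\[
c_1\,\frac{T}{\sqrt\epsilon}\le\ln N(T,\epsilon)\le c_2\,\frac{T}{\sqrt\epsilon}
\qquad\text{for } T\ge T_0,\ 0<\epsilon\le\epsilon_0 .
\]
\end{theorem}

A single state in $\mathcal O$ can be specified to accuracy $\epsilon$ with $O(\epsilon^{-1/2})$ bits. So the flow produces that order of new information in every unit of time.

\subsection{Asymptotics for disjointly supported momenta}

A solution is \emph{interlacing} if $\mu=\sum_{j=1}^K m_j\delta_{x_j}$ and $\nu=\sum_{j=1}^K n_j\delta_{y_j}$ on $\T$, with positive amplitudes and
\[
y_0<x_1<y_1<\dots<x_K<y_K=y_0+\ell .
\]

\begin{theorem}\label{thm:asymptotics}
Suppose that $\mu(0)$ and $\nu(0)$ have disjoint supports. Then there are an interlacing solution $(\tilde u,\tilde v)$ and constants $C,\gamma>0$ such that
\[
d\bigl((u,v)(t),(\tilde u,\tilde v)(t)\bigr)\le Ce^{-\gamma|t|}\qquad\text{for all } t\in\R .
\]
Every continuous, scaling invariant constant of motion on $\X$ has the same value for the two solutions.
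\end{theorem}

In particular, on the circle the internal parameters of a non-interlacing peakon configuration cannot be recovered from such constants of motion.

\section{Proof of the solution formulas}\label{sec:proof-formula}

\subsection{Preparations}

\begin{lemma}\label{lem:profiles}
Formulas \eqref{Phi}--\eqref{Psi} give bijections between profiles and each of the following classes:
\begin{itemize}
\item convex functions $\Phi\colon(0,\infty)\to[0,\infty)$ that tend to $0$ at infinity;
\item closed convex sets $\Gamma\subset[0,\infty)^2$ with $\Gamma+[0,\infty)^2=\Gamma$ and $\inf_\Gamma P=\inf_\Gamma R=0$;
\item positive concave functions $\Psi$ on $(0,\infty)^2$, homogeneous of degree one, with $\Psi(1,\infty)=\Psi(\infty,1)=1$.
\end{itemize}
Pointwise convergence of a sequence of functions $\Phi$ implies pointwise convergence of the corresponding functions $\Psi$.
\end{lemma}

\begin{proof}
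The functions in the first class are the integrals $\int(Q-P)_+\,d\Phi''(Q)$ with $\int_1^\infty Q\,d\Phi''(Q)<\infty$. This is \eqref{Phi}, with $Q=e^s$ and $d\Phi''=e^{-2s}d\kappa$. Their closed epigraphs form the second class.

For $\Gamma$ in the second class, $\Psi$ is positive and homogeneous. It is superadditive because $\Gamma+(1,1)$ is convex. The two limits of $\Psi$ express that $\inf P=\inf R=0$. Conversely, a function in the third class is nondecreasing in each variable, being positive and concave. Hence $\Psi\le\min(X,Y)$, and $\Psi$ arises from exactly one set in the second class, namely $\{\Psi\ge1\}-(1,1)$.

Finally, $\Psi(X,Y)$ is the supremum of the $\lambda\in(0,X)$ for which $Y/\lambda-1-\Phi(X/\lambda-1)\ge0$. This expression is strictly decreasing in $\lambda$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}(a)]
Put $f=u-L_0$. The admissible changes of $\mu$ are those that preserve $L_0$, $L_a$ and $L_b$. So the functions $f$ that occur are the positive continuous functions on $(a,b)$ with
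\begin{equation}\label{admissible}
f-f_{xx}\ge0,\qquad \lim_{x\to a}f/F_a=1,\qquad \lim_{x\to b}f/F_b=1 .
\end{equation}
To see that every such $f$ occurs, note that $e^xf$ is concave in $e^{2x}$. Hence $f_x$ tends to $F_a'(a)$ and $F_b'(b)$ at the endpoints. The measure $f-f_{xx}$ is therefore finite, and gluing $L_0+f$ to the given function outside the cell creates no atoms at $a$ or $b$.

The ratio $\zeta=F_b/F_a$ is a decreasing bijection from $(a,b)$ onto $(0,\infty)$. Thus $f=\Psi(F_a,F_b)$ for a unique homogeneous function $\Psi$, and $\Psi(1,\zeta)=f/F_a$. Since $F_a$ and $F_b$ are independent lines, $\partial_\zeta^2(f/F_a)$ is a positive multiple of $f_{xx}-f$. So \eqref{admissible} says precisely that $\Psi$ is in the third class of Lemma~\ref{lem:profiles}.
\end{proof}

We record two consequences. First, as $x$ runs through the cell, the point
\begin{equation}\label{PR}
(P,R)=\left(\frac{L_a-u}{u-L_0},\ \frac{L_b-u}{u-L_0}\right)=\left(\frac{F_a}{f}-1,\ \frac{F_b}{f}-1\right)
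\end{equation}
runs through the curve $\Psi(1+P,1+R)=1$, and $\Gamma$ is the sum of this curve and $[0,\infty)^2$. Second, if $(\delta,\delta)\in\Gamma$, then $\Psi\ge\min(X,Y)/(1+\delta)$. Since $L_0>0$ in the cell, it follows that
\begin{equation}\label{close}
(\delta,\delta)\in\Gamma\quad\Longrightarrow\quad 0\le\ln\tilde u-\ln u\le\delta .
\end{equation}

\subsection{The equation in a cell is of first order}

In the cell, $v$ coincides with a line, which we denote by $\bar v$. For any line $L$, the Wronskian $W(L)=L\bar v_x-L_x\bar v$ is independent of $x$.

\begin{lemma}\label{lem:first-order}
There is a line $k$, depending continuously on $t$, such that along every characteristic in the closed cell
\begin{equation}\label{first-order}
\frac{du}{dt}=u^2\bar v_x+k .
\end{equation}
\end{lemma}

\begin{proof}
We write the equation in terms of $u^2$, as in \cite[Section~2]{LS17}. With the averaged derivative we have $(u_x^2)_x=2u_xu_{xx}$ as measures, so
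\[
(\partial_x^3-4\partial_x)u^2=-8u_x\mu-4(u\mu)_x .
\]
Using $\bar v_{xx}=\bar v$, we find
\[
(1-\partial_x^2)\bigl(u\bar vu_x-u^2\bar v_x\bigr)=-\tfrac12\bar v\,(\partial_x^3-4\partial_x)u^2
=2(u\bar v\mu)_x-2(u\bar v_x-2u_x\bar v)\mu .
\]
In the open cell, the first equation in \eqref{weak} is therefore equivalent to
\begin{equation}\label{equivalent}
(1-\partial_x^2)\bigl(u_t+u\bar vu_x-u^2\bar v_x\bigr)=0 .
\end{equation}
By Proposition~\ref{prop:flow}, $k=du/dt-u^2\bar v_x$ is continuous in the closed cell. It agrees almost everywhere with the bracket in \eqref{equivalent}, so it is a line for each $t$.
\end{proof}

\subsection{What happens to chords and tangents}

The key point is that chords and tangents solve the same first-order equation as $u$ itself.

\begin{lemma}\label{lem:lines}
Each of $L=L_0,L_a,L_b$ satisfies
\begin{equation}\label{line-eq}
L_t+L\bar vL_x-L^2\bar v_x=k,\qquad\text{that is,}\qquad L_t=W(L)\,L+k .
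\end{equation}
Along every characteristic in the closed cell,
\begin{equation}\label{difference}
\frac{d}{dt}(u-L)=\bigl(u\bar v_x+W(L)\bigr)(u-L).
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be any line that is $C^1$ in $t$. Then $E=L_t-W(L)L-k$ is also a line. By \eqref{first-order},
\begin{equation}\label{with-error}
\frac{d}{dt}(u-L)=u^2\bar v_x+k-L_t-u\bar vL_x=\bigl(u\bar v_x+W(L)\bigr)(u-L)-E .
\end{equation}
Now let $L$ be the line that agrees with $u$ on two distinct characteristics. Then \eqref{with-error} shows that $E$ vanishes at two points, so $E=0$. This proves \eqref{line-eq} for all such chords, including $L_0$.

Keep one characteristic at $a$ and let the other tend to it. The chords converge to $L_a$ for each $t$, with locally uniformly bounded coefficients. So the integrated form of \eqref{line-eq} passes to the limit, and $L_a$ is a $C^1$ solution of \eqref{line-eq}. The same holds for $L_b$. Now \eqref{difference} follows from \eqref{with-error}.
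\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}(b) and (c)]
By \eqref{line-eq}, the Lipschitz function $\tilde u=\min(L_a,L_b)$ satisfies \eqref{equivalent} in the cell. So $\tilde m\,\delta_{\tilde x}$ satisfies the first equation in \eqref{weak}, with coefficients computed from $(\tilde u,v)$. By Proposition~\ref{prop:flow}, the part of $\mu$ outside the cell satisfies that equation by itself. This part and the measure $\nu$ live where $\tilde u=u$ and $\tilde u_x=u_x$, so their equations are unaffected by the replacement. Hence $(\tilde u,v)$ is a solution. By uniqueness it does not depend on the profile, and neither do its characteristics $a$ and $b$.

Next apply \eqref{difference} to the quotients in \eqref{PR}. The term $u\bar v_x$ cancels, and along every characteristic
\[
\dot P=W(F_a)\,P,\qquad \dot R=W(F_b)\,R .
\]
Evaluating the Wronskians at $a$ and at $b$, respectively, gives $W(F_a)=-\dot\theta_1$ and $W(F_b)=\dot\theta_2$. This proves the formula for $\Gamma(t)$. It means that $\Phi(P,t)=e^{\theta_2}\Phi(e^{\theta_1}P,0)$, which by \eqref{Phi} is the formula for $\kappa(t)$.
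\end{proof}

\section{Proof of chaos}\label{sec:proof-chaos}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
By Theorem~\ref{thm:formula}, the points of $\Sigma$ correspond bijectively to profiles, and $(\tilde u,v)$ is always the pair \eqref{pair}. For this pair $A=B=2h\sinh(\ell/2)$ and $v(a)=v(b)=h\coth(\ell/2)$, so
\[
\theta_1=\theta_2=ct\tanh(\ell/2).
\]
After the time $\tau$ the cell has returned to its initial position on $\T$. Hence $S$ acts on profiles as the translation
\begin{equation}\label{shift}
\kappa\mapsto\kappa(\,\cdot\,+s_0),\qquad s_0=\ell\tanh(\ell/2).
\end{equation}
It is a homeomorphism by Proposition~\ref{prop:flow}. The functions $u$ in $\Sigma$ are uniformly Lipschitz. So by Lemma~\ref{lem:profiles}, pointwise convergence of $\Phi$ implies convergence in $\Sigma$.

(a) Given $w\in[1,\cosh s_0]^\Z$, let $\Phi_w$ be the piecewise linear function with nodes
\[
\bigl(w_ke^{ks_0},\,w_ke^{-ks_0}\bigr),\qquad k\in\Z .
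\]
The abscissas increase with $k$, since $\cosh s_0<e^{s_0}$. The linear function $e^{-ks_0}P+e^{ks_0}R$ equals $2w_k$ at the $k$th node, and it is at least $2\cosh s_0\ge2w_k$ at all other nodes. So $\Phi_w$ has a supporting line at each node. It is therefore convex, and it defines a profile.

The map $S$ acts on the nodes by $\diag(e^{-s_0},e^{s_0})$, which shifts the sequence $w$. The node $(w_0,w_0)$ gives $\Psi(1,1)=1/(1+w_0)$. Thus, by \eqref{formula} and \eqref{pair-lines},
\[
u(0,k\tau)=\frac{2h}{\sinh\ell}+\frac{h\tanh(\ell/2)}{1+w_k}.
\]
Let $J$ be the range of the right-hand side. The map $w\mapsto(u,v)$ is continuous and injective on a compact space, so it is a homeomorphism onto its image. The shift on $J^\Z$ contains the full shift on any finite number of symbols, so its entropy is infinite.

(b) Let $g$ be a homeomorphism of a compact metric space $\Omega$. Choose continuous functions $\varphi_i\colon\Omega\to[0,1]$, $i\ge1$, that separate points. For $p\in\Omega$ put
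\[
\kappa_p=\sum_{k\in\Z}\sum_{i\ge1}2^{-i}\varphi_i(g^kp)\,\delta_{(k+2^{-i})s_0}.
\]
The map $p\mapsto\kappa_p$ is injective, and \eqref{shift} takes $\kappa_p$ to $\kappa_{gp}$. By dominated convergence, $\Phi(P)$ depends continuously on $p$ for every $P>0$. This gives the required embedding.

(c) Let $\kappa$ have atoms at the points of a Poisson process of rate one, with independent exponential weights of mean one. It is almost surely a profile, since $\int_0^\infty e^{-s}d\kappa$ has mean one. Its restrictions to the intervals $[ks_0,(k+1)s_0)$, translated back to $[0,s_0)$, are independent and have a common law which is not purely atomic. So \eqref{shift} is a Bernoulli shift of infinite entropy, and the injective Borel map $\kappa\mapsto(u,v)$ carries it to $\Sigma$. Almost surely $\Phi(0+)=\infty$ and the boundary of $\Gamma$ is a locally finite polygon. Then $u$ is a countable sum of peakons.

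For the support, note that every $\Phi$ is a pointwise limit of functions coming from finitely supported profiles. Fix such a profile $\kappa^*$. Let $E_j$ be the event that
\begin{itemize}
\item on $[-j,j]$, the measure $\kappa$ has as many atoms as $\kappa^*$, with positions and weights within $1/j$ of those of $\kappa^*$, and
\item $\int_{(j,\infty)}e^{-s}\,d\kappa<1/j$.
\end{itemize}
For large $j$ this event has positive probability, by independence and Markov's inequality. Atoms to the left of $-j$ do not affect $\Phi(P)$ for $P\ge e^{-j}$. So for any choice of $\kappa_j\in E_j$ we have $\Phi_j\to\Phi^*$ pointwise. Hence every neighbourhood of the point given by $\kappa^*$ has positive measure.

(d) A mixing measure of full support makes $S$ topologically mixing, and it forces continuous invariant functions to be constant. For finitely supported $\kappa^*$, the profile $\sum_{k\in\Z}\kappa^*(\,\cdot\,+kjs_0)$ is fixed by $S^j$, and its function $\Phi$ tends pointwise to $\Phi^*$ as $j\to\infty$. So periodic points are dense.
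\end{proof}

\section{Absence of collisions and asymptotics}

\begin{lemma}\label{lem:bounds}
For every interlacing solution there is a $\gamma>0$ such that, for all $t\in\R$ and all $j$,
\[
m_j\ge\gamma|\mu|,\qquad n_j\ge\gamma|\nu|,\qquad y_j-x_j\ge\gamma,\qquad x_j-y_{j-1}\ge\gamma,
\]
and such that in each cell $(y_{j-1},y_j)$
\begin{equation}\label{cell-bounds}
\dot\theta_1\ge\gamma,\qquad\dot\theta_2\ge\gamma,\qquad \max(F_a,F_b)\ge\gamma\,\|u\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
In the $j$th cell, $A_j=2m_j\sinh(y_j-x_j)$ and $B_j=2m_j\sinh(x_j-y_{j-1})$. Write $\alpha_j^\pm=u(y_j)\,v_x(y_j\pm)$ and $\beta_j=u_x(y_j)\,v(y_j)$. By \eqref{difference} at the endpoints of the cell, and by \eqref{weak},
\[
\frac{\dot A_j}{A_j}=\alpha_j^-+\alpha_{j-1}^+-\beta_{j-1},\qquad
\frac{\dot B_j}{B_j}=\alpha_j^-+\alpha_{j-1}^+-\beta_j,\qquad
\frac{\dot n_j}{n_j}=\beta_j-\alpha_j^--\alpha_j^+ .
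\]
Summing over a period shows that $\prod_jn_jA_j$ and $\prod_jn_jB_j$ are constant.

By \eqref{basic} and the conservation of $H$, the product $|\mu||\nu|$ stays between two positive constants. Hence
\[
\prod_{j=1}^K\frac{m_j}{|\mu|}\cdot\frac{n_j}{|\nu|}\cdot\sinh(y_j-x_j)
\]
is bounded away from zero. Every factor is bounded above, so every factor is bounded away from zero. The same argument applies with $\sinh(x_j-y_{j-1})$. Now \eqref{cell-bounds} follows from \eqref{basic}, \eqref{F} and \eqref{clocks}, since $\max(F_a,F_b)\ge F_a(x_j)=F_b(x_j)$ throughout the cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics}]
The two supports are a positive distance apart. They therefore split into finitely many groups of alternating type, lying in disjoint closed arcs. Replace each group of $\nu$ by its effective peakon, which lies in the same arc. By Theorem~\ref{thm:formula}(b), with $u$ and $v$ interchanged, this gives a solution $(u,\tilde v)$. Doing the same for $\mu$ gives an interlacing solution $(\tilde u,\tilde v)$.

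Consider a cell of $(u,\tilde v)$ between two consecutive peakons of $\tilde v$. The measure $\mu$ vanishes near both endpoints. By \eqref{PR}, $\Gamma(0)$ then contains points $(P_0,0)$ and $(0,R_0)$. So $\Gamma(t)$ contains $(P_0e^{-\theta_1},0)$ and $(0,R_0e^{\theta_2})$. By \eqref{close} and \eqref{cell-bounds},
\[
0\le\ln\tilde u-\ln u\le\min\bigl(P_0e^{-\theta_1},R_0e^{\theta_2}\bigr)\le Ce^{-\gamma|t|}.
\]
The estimate for $v$ follows in the same way from the solution $(\tilde u,v)$.

By Lemma~\ref{lem:bounds}, suitable scalings of $(\tilde u,\tilde v)(t_k)$ converge in $\X$ along some sequence $t_k\to\infty$. The same scalings of $(u,v)(t_k)$ have the same limit. This proves the statement about constants of motion.
\end{proof}

\section{The lower bound for the entropy}\label{sec:lower}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:entropy}]
Interlacing configurations are dense in $\X$, so there is an interlacing solution $(\tilde u,v)$ starting in $\mathcal O$. We vary the profile in its first cell. With $\gamma$ from Lemma~\ref{lem:bounds}, define $t_1$ by $e^{\gamma t_1}=6$, and put
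\[
D_k=\diag\bigl(e^{\theta_1(kt_1)},e^{-\theta_2(kt_1)}\bigr).
\]
Then $\Gamma(kt_1)=D_k^{-1}\Gamma(0)$. The first diagonal entry of $D_k^{-1}D_j$ is at least $6$ if $j>k$, and the second is at least $6$ if $j<k$.

Fix $k_0\ge1$ so that the closed ball of radius $6^{1-k_0}$ around $(\tilde u,v)(0)$ lies in $\mathcal O$. Let $k_1=\lfloor T/t_1\rfloor\ge k_0$. For an integer $M\ge1$, put
\[
p_i=1+i/M,\qquad Z_i=(p_i,1/p_i)\qquad(1\le i\le M).
\]
For each subset $E$ of $\{k_0,\dots,k_1\}\times\{1,\dots,M\}$, let $\Gamma_E$ be the sum of $[0,\infty)^2$ and the convex hull of the points
\begin{equation}\label{generators}
D_{k_0-1}(0,1),\qquad D_{k_1+1}(1,0),\qquad D_kZ_i\quad\bigl((k,i)\in E\bigr).
\end{equation}
This set defines a profile, and hence a solution $(u_E,v)$. By \eqref{close}, the solution starts in $\mathcal O$.

Suppose that $(k,i)\in E\setminus E'$, and consider the time $kt_1$. Let $\Lambda(P,R)=P/p_i+p_iR$ and $\delta=1/(4M^2)$. For $j\ne i$,
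\[
\Lambda(Z_j)=2+\frac{(p_i-p_j)^2}{p_ip_j}\ge2+\delta .
\]
If a point in \eqref{generators} involves $D_j$ with $j\ne k$, then its image under $D_k^{-1}$ has $P\ge6$ or $R\ge3$, so $\Lambda\ge3$ there. Thus
\[
Z_i\in D_k^{-1}\Gamma_E,\qquad\text{while}\qquad\Lambda\ge2+\delta\ \text{ on }D_k^{-1}\Gamma_{E'} .
\]
Choose the point $x$ of the cell where $(F_a,F_b)=\lambda\,(1+p_i,\,1+1/p_i)$ for some $\lambda>0$. By \eqref{cell-bounds}, $\lambda\ge\gamma\|\tilde u\|_\infty/3$. At this point, \eqref{Psi} gives $u_E-L_0\ge\lambda$. For $f'=u_{E'}-L_0$ it gives
\[
\frac{\lambda}{f'}\Bigl(2+p_i+\frac1{p_i}\Bigr)-\Bigl(p_i+\frac1{p_i}\Bigr)\ge2+\delta,
\]
so $\lambda/f'\ge1+\delta/5$. Hence $u_E-u_{E'}\ge\lambda\delta/6$. Since $u_{E'}\le\tilde u$, the distance between the two solutions exceeds $c_0/M^2$, where $c_0>0$ depends only on $\gamma$.

We have found $2^{M(k_1-k_0+1)}$ solutions starting in $\mathcal O$, any two of which are more than $c_0/M^2$ apart at some time in $[0,T]$. By Proposition~\ref{prop:flow}, this remains true after a sufficiently slight smoothing of the initial data with the heat kernel, which makes $m$ and $n$ smooth and positive. Taking $M=\lfloor\sqrt{c_0/\epsilon}\rfloor$ proves the lower bound.
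\end{proof}

\section{Characteristic curves}\label{sec:char}

\subsection{Construction of the flow}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
\emph{Local existence.} Let $\mathcal B$ be the Banach algebra of everywhere defined, complex, periodic functions of bounded variation. Let $\mathcal A$ be the Banach algebra of periodic Lipschitz functions whose derivative agrees almost everywhere with an element of $\mathcal B$. For initial measures $\mu_0$ and $\nu_0$, the operators
\[
I_\pm\varphi(\xi)=\frac12\int_\R\bigl(1\pm\sgn(\xi-\eta)\bigr)e^{-|\xi-\eta|}\varphi(\eta)\,d\mu_0(\eta)
\]
are bounded on $\mathcal B$, with norm at most $C|\mu_0|$. Given $(r,\rho,\sigma)\in\mathcal A\times\mathcal B\times\mathcal B$, put $q=\xi+r$ and
\[
U=e^{-r}I_+(e^r\rho)+e^rI_-(e^{-r}\rho),\qquad
U'=-e^{-r}I_+(e^r\rho)+e^rI_-(e^{-r}\rho).
\]
Define $V$ and $V'$ in the same way from $\sigma$ and $\nu_0$. In the sense of distributions,
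\begin{equation}\label{xi-derivatives}
\partial_\xi U=q_\xi U',\qquad\partial_\xi U'=q_\xi U-2\rho\mu_0 .
\end{equation}
So $U,V\in\mathcal A$ and $U',V'\in\mathcal B$ are holomorphic functions of $(r,\rho,\sigma)$, bounded on bounded sets. Consider the system
\begin{equation}\label{lagrange}
\dot r=UV,\qquad\dot\rho=(UV'-2U'V)\rho,\qquad\dot\sigma=(U'V-2UV')\sigma,
\end{equation}
with initial value $(0,1,1)$. By Picard iteration it has a bounded holomorphic solution for complex $|t|\le2t_0$. Both $t_0>0$ and the bound depend only on an upper bound for $|\mu_0|+|\nu_0|$.

For real $t$ the solution is real, and $\rho,\sigma>0$. By \eqref{xi-derivatives}, $\partial_tq_\xi=(U'V+UV')q_\xi$, so $q$ is an increasing bi-Lipschitz map. Let $\mu$ and $\nu$ be the images of $\rho\mu_0$ and $\sigma\nu_0$ under $q$. Then $U,U',V,V'$ are the compositions of $u,u_x,v,v_x$ with $q$, and \eqref{lagrange} gives \eqref{weak}. The stated regularity in $(x,t)$ follows from the analyticity of $t\mapsto(r,U,V)\in\mathcal A^3$.

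\emph{Global existence.} The function $w=uv_x-u_xv$ has bounded variation, equals the average of its one-sided limits, and satisfies $dw=2v\,d\mu-2u\,d\nu$. Differentiating $H=\iint G(x-y)\,d\mu(x)\,d\nu(y)$ by means of \eqref{lagrange} gives
\[
\dot H=\int_\T2vw\,d\mu-\int_\T2uw\,d\nu=\int_\T w\,dw=0 .
\]
By \eqref{basic}, the quantities $uv$, $|u_xv|$ and $|uv_x|$ are at most $CH$. Hence $|\mu|^{\pm1}$ and $|\nu|^{\pm1}$ grow at most exponentially, and the construction can be repeated for all time.

\emph{Uniqueness.} For any solution, $uv$ is continuous and Lipschitz in $x$; let $q$ be its flow. Duhamel's formula for the linear continuity equation shows that the pullback $\hat\mu$ of $\mu$ under $q$ satisfies
\[
\hat\mu(t)=\mu_0+\int_0^t\bigl((uv_x-2u_xv)\circ q\bigr)\,\hat\mu\,dt' .
\]
Thus $\hat\mu=\rho\mu_0$, where $\rho=\exp\int_0^t(uv_x-2u_xv)\circ q\,dt'$, and similarly for $\nu$. So $(q-\xi,\rho,\sigma)$ is a bounded solution of the integrated form of \eqref{lagrange}. The right-hand side is locally Lipschitz also in the supremum norm, and Gronwall's inequality gives uniqueness.

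\emph{Smoothness.} Suppose that $\mu_0$ and $\nu_0$ have smooth densities. By \eqref{xi-derivatives}, the functions $U,U',V,V'$ have one more bounded $\xi$-derivative than $q_\xi,\rho,\sigma$. The latter are exponentials of time integrals of polynomials in the former. By induction, all of them are smooth in $\xi$, and by \eqref{lagrange} also in $t$.

\emph{Continuity.} Take a convergent sequence of initial values in $\X$. On a bounded time interval, the functions $u$, $v$, $q$ and $q^{-1}$ are uniformly Lipschitz, and the masses are bounded above and away from zero. So a subsequence converges uniformly. The limit measures are bounded by $e^{C|t|}$ times the images of $\mu_0$ and $\nu_0$ under the limiting homeomorphism $q$. Hence they have no common atoms.

For a test function $\varphi$,
\begin{multline*}
\int\varphi\,(uv_x-2u_xv)\,d\mu=\iint(\varphi u)(x)\,G'(x-y)\,d\mu(x)\,d\nu(y)\\
-\iint\bigl((\varphi v)(x)-(\varphi v)(y)\bigr)G'(x-y)\,d\mu(x)\,d\mu(y).
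\end{multline*}
The second integrand is continuous. The first is bounded and continuous off the diagonal, which is a null set for the limit of $\mu\otimes\nu$. So the first equation in \eqref{weak} passes to the limit, and so does the second. By uniqueness, the whole sequence converges.
\end{proof}

\subsection{The upper bound for the entropy}

We use Bronshtein's theorem~\cite{Br}: on a compact interval, the convex functions with given bounds on their supremum norm and Lipschitz constant can be covered by $\exp(C\delta^{-1/2})$ balls of radius $\delta$ in the supremum norm. On $[0,\ell]$, a real function in the unit ball of $\mathcal A$ is a difference of two such functions. So the same covering bound holds for these functions, for all $\delta>0$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:entropy}]
Let $\mathcal N$ be the set of points of $\X$ with $|\mu|=|\nu|$ in a fixed compact subinterval of $(0,\infty)$. Since $\mathcal O$ is bounded and $H$ is conserved, the subinterval can be chosen so that every solution starting in $\mathcal O$ is at all times a scaling of a point of $\mathcal N$. The scaling parameter satisfies $|\beta(0)|\le C$ and $|\dot\beta|\le C$.

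For initial values in $\mathcal N$, each of $r,U,V$ is holomorphic and uniformly bounded in $\mathcal A$ for $|t|\le2t_0$. It therefore has an expansion
\[
\sum_{k\ge0}f_k\,(t/t_0)^k,\qquad f_k\text{ real},\qquad\|f_k\|_{\mathcal A}\le C\,2^{-k}.
\]
Approximate each $f_k$ uniformly to within $(3/4)^k\epsilon$. The logarithm of the total number of choices is at most
\[
C\sum_{k\ge0}\bigl((3/2)^k\epsilon\bigr)^{-1/2}\le C\epsilon^{-1/2}.
\]
If two initial values lead to the same choices, then their functions $q,U,V$ differ by at most $C\epsilon$ for $0\le t\le t_0$. Since $u$ and $v$ are uniformly Lipschitz and bounded below, the two solutions are within distance $C\epsilon$ on this time interval. Thus $\mathcal N$ splits into at most $\exp(C\epsilon^{-1/2})$ classes with this property.

For a solution starting in $\mathcal O$, record at each time $jt_0\le T$ the class of the corresponding point of $\mathcal N$ and the integer $\lfloor\beta/\epsilon\rfloor$. For $\epsilon\le1$, the number of possible records is at most
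\[
\bigl(C\epsilon^{-1}\exp(C\epsilon^{-1/2})\bigr)^{1+T/t_0}.
\]
Two solutions with the same record stay within distance $C'\epsilon$ on $[0,T]$. Replacing $\epsilon$ by $\epsilon/C'$ completes the proof.
\end{proof}

\end{document}
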